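\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{times}
\usepackage{algorithm}
\usepackage{algpseudocode}

\algnewcommand\Input{\item[\textbf{Input:}]}
\algnewcommand\Output{\item[\textbf{Output:}]}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hu}{\hat{u}}

\title{Finding Well-Supported Correlated Equilibria of Many-Player Games
with Exponentially Many Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
A correlated equilibrium is a lottery over recommendations that no player
wishes to disobey. It can be approximated in two senses. In an
$\eps$-correlated equilibrium, disobedience gains at most $\eps$ on average
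over the recommendations. In an $\eps$-well-supported correlated
equilibrium, it gains at most $\eps$ after every recommendation, however
rare.

We show that in any game with $k$ players and $N$ actions per player, an
$\eps$-well-supported correlated equilibrium can be found by a deterministic
protocol that communicates $(k\log N/\eps)^{O(1/\eps^3)}$ bits. The same
algorithm can be run with $N\cdot(k\log N/\eps)^{O(1/\eps^3)}$ randomized
payoff queries. It also gives a polynomial time approximation scheme for
extensive-form games with an unbounded number of players.

For fixed $\eps$, the best earlier communication bound that we know of is
polynomial in $N$, even for two players. Peng and Rubinstein, and Dagan,
Daskalakis, Fishelson and Golowich (both STOC 2024), obtained bounds
polylogarithmic in $N$ for the average notion. Their guarantee does not
extend to individual recommendations.
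\end{abstract}

\thispagestyle{empty}
\newpage
\setcounter{page}{1}

\section{Introduction}

\paragraph{Problem statement and motivation.}
This paper studies how much must be learned about a game in order to find
an approximate correlated equilibrium~\cite{Aumann} in which every
recommendation is worth following. There are $k$ players, each with at most
$N$ actions and with payoffs in $[0,1]$. A mediator draws an action profile
from a known distribution and privately tells each player her own action.
The {\em regret} of a recommendation is the most that the player can gain,
in conditional expectation, by playing something else. The distribution is
an {\em $\eps$-correlated equilibrium} if, for each player, the average
regret of her recommendations is at most $\eps$. It is
{\em $\eps$-well-supported}~\cite{GR} if every recommendation of positive
probability has regret at most $\eps$.

A player decides whether to obey after she hears her recommendation, and
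only the second notion controls her incentives at that moment. An
$\eps$-correlated equilibrium may recommend an action that is much worse
than another one whatever the opponents do. If the player ignores such
advice, then her opponents may have reason to ignore theirs. A
well-supported equilibrium has no such defect. In particular, its actions
survive the iterated removal of actions that are dominated by a margin
greater than $\eps$, because the first of them to be removed would have
regret greater than $\eps$.

Babichenko and Rubinstein~\cite{BR} asked whether two players, each knowing
only her own payoffs, can find an approximate correlated equilibrium by
exchanging $\mathrm{polylog}(N)$ bits. For the average notion the answer is
now known to be positive~\cite{PengR,DDFG}. To our knowledge, the question
has remained open for the well-supported notion, as have the corresponding
questions about payoff queries and about extensive-form games. Can every
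recommendation be made nearly optimal at a cost polynomial in $k$ and
$\log N$?

\paragraph{Our results.}
We show that this is possible for every fixed $\eps>0$. We give a
deterministic protocol that finds an $\eps$-well-supported correlated
equilibrium with $(k\log N/\eps)^{O(1/\eps^3)}$ bits of communication. For
two players and fixed $\eps$, this is $\mathrm{polylog}(N)$. The exponent
does not depend on the number of players. Thus the bound is polynomial when
there are many players and each has exponentially many actions.

The same algorithm has two other implementations. The first makes
$N\cdot(k\log N/\eps)^{O(1/\eps^3)}$ randomized payoff queries. For fixed
$k$ and fixed $\eps<1$ this is optimal up to polylogarithmic factors, since
finding one hidden dominant action takes $\Omega(N)$ queries. The factor
polynomial in $k$ cannot be made polylogarithmic~\cite{GR}. The second
implementation is for extensive-form games with perfect recall, where a
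recommendation is an entire pure strategy. It runs in randomized polynomial
time for every fixed $\eps$, with the number of players part of the input.

Our exponent is cubic in $1/\eps$, whereas an exponent linear in $1/\eps$
suffices for the average notion~\cite{PengR}. We do not know whether this
loss is necessary.

\paragraph{Previous work.}
Papadimitriou and Roughgarden~\cite{PapR} and Jiang and
Leyton-Brown~\cite{JLB} computed exact correlated equilibria in time
polynomial in $k$ and $N$, given access to expected payoffs. Hart and
Mansour~\cite{HM} obtained a protocol with polynomial communication.
Applied to a game with rounded payoffs, their protocol finds an
$\eps$-well-supported equilibrium with
$\mathrm{poly}(k,N,\log(1/\eps))$ bits. This is the best earlier
communication bound for our problem that we know of. For two players we know
of no earlier query bound below $N^2$. Ganor and Karthik~\cite{GK} showed
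that communication polynomial in $N$ is necessary when $\eps$ is a
sufficiently small inverse polynomial in $N$.

No-regret dynamics~\cite{FV,HMC,BM} converge to the average notion. Peng and
Rubinstein~\cite{PengR} and Dagan et al.~\cite{DDFG} reduced the number of
rounds to $(\log N/\eps)^{O(1/\eps)}$. For fixed $\eps$ they deduced
polylogarithmic communication, nearly linear query complexity, and an
approximation scheme for extensive-form games. These two papers are the
closest to ours. For recent work on the complexity of correlated equilibria
in games with very large action sets, see~\cite{ADFGSZ,CHPS}.

Goldberg and Roth~\cite{GR} showed that the two notions can differ
exponentially in cost. With two actions per player, the average notion takes
a number of queries logarithmic in $k$, and the well-supported notion takes
$\Omega(k)$. Our result shows that for fixed $\eps$ there is no comparable
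separation in the number of actions. For Nash equilibria, a simple pruning
step converts the average notion into the well-supported one~\cite{CDT},
and both require $N^{2-o(1)}$ bits for two players and a small constant
$\eps$~\cite{GoosR}. Babichenko~\cite{Survey} surveys the area.

\paragraph{Our contribution.}
Pruning a correlated equilibrium can destroy it. Suppose that two players
choose numbers in $\{1,\dots,N\}$, where $N\ge4$. A player earns $1$ if her
number exceeds the other by exactly one, and $0$ otherwise. Take the uniform
distribution on the ordered pairs of adjacent numbers in $\{1,\dots,N-1\}$.
Only the recommendation $1$ has positive regret, so this is an
$O(1/N)$-correlated equilibrium. Yet in every distribution on these pairs,
the smallest number used has regret $1$. Deleting one bad recommendation
exposes the next, until nothing is left.

We stop such cascades by creating a gap between scales. Suppose that each
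recommendation violates its constraint by at most a fixed additive amount,
while the total unnormalized mass grows exponentially. If there are few
recommendations, then eventually a wide range of masses contains none of
them. Everything below this range can be deleted without harming anything
above it. The underlying principle is that a global error bound certifies
all heavy indices, and that changes to much lighter indices cannot undo
this. It was used by Ostrovsky, Rabani and Yousefi~\cite{ORY} for strict
matrix balancing.

The gap cannot simply be applied at the end of a no-regret process, which
creates new recommendations faster than it creates scales. We therefore
arrange the recommendations in $O(1/\eps)$ levels and prune inside a
recursion, one level at a time. The recommendations of a level stay fixed
while their mass grows. The deeper levels arrive in pieces that are already
correct, and these pieces are kept or deleted whole. All players are handled
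together at each level, which keeps $k$ out of the exponent.

Several ingredients are borrowed. Nested learners, and a sum that telescopes
over their levels, come from~\cite{PengR,DDFG}. Giving each recommendation
its own learner comes from~\cite{BM}. At the bottom of the recursion we
choose product distributions that cancel a weighted sum of incentive
constraints, as in~\cite{HS,PapR}, and we analyze the weights as in the
product update of~\cite{CMS}. We also use the standard doubling trick and
the sampling method of~\cite{Althofer,LMM}.

\section{Preliminaries}\label{sec:prelim}

There are $k\ge2$ players. Player $p$ has an action set $A_p$ of size at most
$N$, where $N\ge2$, and a payoff function
$u_p:A_1\times\dots\times A_k\to[0,1]$. We write $s_{-p}$ for a profile $s$
without its $p$-th entry. Functions of actions are extended to distributions
by taking expectations. We write $\log$ for the binary logarithm.

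\begin{definition}\label{def:ws}
A distribution on action profiles is an {\em $\eps$-well-supported
correlated equilibrium} if, for every player $p$ and all $a,b\in A_p$ with
$\Pr[s_p=a]>0$,
$$
\mathbb{E}\left[u_p(b,s_{-p})-u_p(s)\mid s_p=a\right]\le\eps .
$$
\end{definition}

In the communication model, player $p$ knows only $u_p$, messages are
broadcast, and at the end all players must know the distribution. In the
query model, a query is an action profile and the answer is its list of
payoffs.

Fix $\eps\in(0,1]$ and put
$$
D=\lceil 21/\eps\rceil,\quad \delta=1/D,\quad M=\lceil D^2\ln N\rceil,\quad
S=\lceil 100\,kD^6\ln N\rceil,\quad n=kS^D .
$$
We use freely that $n$ exceeds $10^6$, $4k$, $2D^2$ and $2(M+1)$.

We need two standard facts. A {\em learner} for player $p$ receives weights
$\theta_t\in[0,1]$ and vectors $r_t\in[0,1]^{A_p}$ for $t=1,2,\dots$. Before
step $t$ it holds the distribution
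$h_t(b)\propto\exp\big(\delta\sum_{i<t}\theta_ir_i(b)\big)$ on $A_p$.

\begin{lemma}[Exponential weights; see~\cite{AHK}]\label{lm:hedge}
For every finite sequence of steps and every $b\in A_p$,
$$
\sum_t\theta_t\big(r_t(b)-r_t(h_t)\big)\le D\ln N+\delta\sum_t\theta_t .
$$
\end{lemma}

\noindent
(Since $e^y\le1+y+y^2$ on $[0,1]$, step $t$ raises the logarithm of the
normalizing constant by at most $\delta\theta_tr_t(h_t)+\delta^2\theta_t$.
Summing over $t$ gives the bound.)

A {\em menu} for player $p$ is a list of $S$ of her actions, with repetitions
allowed. We identify it with the uniform distribution on the list. A menu
$\sigma$ is {\em accurate} for a distribution $h$ on $A_p$ if
$u_p(\sigma,s_{-p})\ge u_p(h,s_{-p})-\delta$ for every $s_{-p}$. Hoeffding's
inequality and a union bound give the second fact.

\begin{lemma}[Sampling; see~\cite{Althofer,LMM}]\label{lm:sample}
A list of $S$ independent samples from $h$ is accurate for $h$ with
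probability at least $1-N^{k}e^{-2\delta^2S}$.
\end{lemma}

Our algorithm sees the game only through {\em evaluations}. An evaluation for
player $p$ at a product distribution $x$ is a vector $\hu\in[0,1]^{A_p}$. It
is {\em accurate} if $|\hu(b)-u_p(b,x_{-p})|\le\delta$ for all $b\in A_p$.

It is convenient to label recommendations and to leave distributions
unnormalized. A {\em signal} is a triple $v=(p,\ell,a)$, with {\em owner}
$p$, {\em level} $\ell$ and action $a_v=a\in A_p$. A signal profile $z$ has
one signal $z_p$ for each player, and its payoffs are those of its actions. A
{\em plan} is a finitely supported nonnegative measure $\mu$ on signal
profiles. Its total mass is $|\mu|$. For a signal $v$ owned by $p$ and an
action or distribution $b$ on $A_p$, put
$$
\mu(v)=\sum_{z:\,z_p=v}\mu(z),\qquad
G_\mu(v,b)=\sum_{z:\,z_p=v}\mu(z)\big(u_p(b,z_{-p})-u_p(z)\big).
$$
Both quantities are linear in $\mu$, and $|G_\mu(v,b)|\le\mu(v)$. Hence an
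inequality $G_\mu(v,b)\le\gamma\mu(v)$ is preserved under scaling and
addition of plans, and it holds trivially when $\mu(v)=0$.

\begin{definition}
A signal $v$ owned by $p$ is {\em settled} in $\mu$ if
$G_\mu(v,b)\le21\delta\,\mu(v)$ for all $b\in A_p$. A plan $\mu$ has
{\em spread at most $\Lambda$} on a set $U$ of signals if every $v\in U$ has
$\mu(v)=0$ or $\mu(v)\ge|\mu|/\Lambda$.
\end{definition}

We end this section with the lemma that removes additive errors.

\begin{lemma}\label{lm:prune}
Let $U$ be a set of at most $n$ signals, let $\Lambda\ge1$ and $\tau_0>0$,
and put $K=nD\Lambda$. Let $\mu=\sum_i\mu_i$, where each piece $\mu_i$ has
spread at most $\Lambda$ on $U$. Suppose that
$\max_{v\in U}\mu(v)\ge\tau_0K^n$. Then there is a threshold
$\tau\in\{\tau_0K^j:0\le j<n\}$ such that no $v\in U$ has
$\mu(v)\in[\tau,K\tau)$. Call $v\in U$ {\em light} if $\mu(v)<\tau$, and let
$\mu'$ be the sum of the pieces that give no mass to light signals. Then:
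\begin{enumerate}[(i)]
\item $\mu'\ne0$, and every $v\in U$ has $\mu'(v)=0$ or $\mu'(v)\ge\tau_0$.
\item If $v\in U$, $0\le\gamma\le1-3\delta$ and
$G_\mu(v,b)\le\gamma\mu(v)+\delta\tau_0$, then
$G_{\mu'}(v,b)\le(\gamma+3\delta)\mu'(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $n$ intervals $[\tau_0K^j,\tau_0K^{j+1})$, $0\le j<n$, are disjoint. The
largest of the masses $\mu(v)$, $v\in U$, lies in none of them, and there are
at most $n-1$ other masses. So one interval contains no mass, and we take
$\tau$ to be its left end.

A light signal has $\mu'(v)=0$, so both claims hold for it. Each deleted
piece satisfies $|\mu_i|\le\Lambda\mu_i(v)$ for some light $v$. Therefore
$$
|\mu-\mu'|\le\Lambda\sum_{v\text{ light}}\mu(v)\le\Lambda n\tau=\delta K\tau .
$$
Now let $v\in U$ not be light. Such a signal exists, and it has
$\mu(v)\ge K\tau$. Thus $|\mu-\mu'|\le\delta\mu(v)$, and
$\mu'(v)\ge(1-\delta)\mu(v)\ge\tau_0$. This proves (i). For (ii), since
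$\tau_0\le\mu(v)$,
$$
G_{\mu'}(v,b)\le G_\mu(v,b)+|\mu-\mu'|\le(\gamma+2\delta)\mu(v)
\le\frac{\gamma+2\delta}{1-\delta}\,\mu'(v)\le(\gamma+3\delta)\mu'(v),
$$
where the last step uses $\gamma+3\delta\le1$.
\end{proof}

\noindent
To {\em prune} $\mu$ is to replace it by $\mu'$, using the smallest valid
threshold. This requires no knowledge of the payoffs.

\section{Well-Supported Equilibria}\label{sec:main}

This section describes the algorithm and bounds its cost. The algorithm is a
recursive procedure Settle (Algorithm~\ref{alg:settle}), whose base case is
a procedure Blend (Algorithm~\ref{alg:blend}). We prove the following.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ and every game with $k$ players and at most $N$
actions per player, an $\eps$-well-supported correlated equilibrium, given as
an explicit mixture of product distributions, can be found
\begin{enumerate}[(a)]
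\item by a deterministic protocol that communicates
$(k\log N/\eps)^{O(1/\eps^3)}$ bits;
\item with probability at least $1-N^{-k}$, using
$N\cdot(k\log N/\eps)^{O(1/\eps^3)}$ payoff queries;
\item with probability at least $1-2^{-m}$, in time
$(m/\eps)^{O(1/\eps^3)}$, if the game is the normal form of an
extensive-form game with perfect recall, given as a tree with rational data
and description length $m$.
\end{enumerate}
The constants in the exponents are absolute.
\end{theorem}

Both procedures take a {\em menu system} as input. A menu system $\F$ of
depth $\ell\le D+1$ consists of sets of signals $V_1,\dots,V_\ell$ and a menu
$\sigma_v$ for each signal $v$ of $V_{<\ell}=V_1\cup\dots\cup V_{\ell-1}$.
The set $V_1$ contains one signal of level $1$ for each player, with an
arbitrary action. The set $V_{i+1}$ consists of the signals $(p,i+1,b)$ such
that $b$ appears in the menu of a signal of $V_i$ owned by $p$. Thus
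$|V_i|\le kS^{i-1}$, and levels $1,\dots,D$ contain at most $n$ signals in
total. Choosing a menu for each signal of $V_\ell$ extends $\F$ to depth
$\ell+1$.

In a system of depth $D+1$, each player has a random walk. It starts at her
signal in $V_1$ and moves from $v$ to the signal of the next level whose
action is drawn from $\sigma_v$. For $v\in V_{<D+1}$, let $\pi(v)$ be
$\delta$ times the probability that its owner's walk visits $v$. Let $V^p$ be
the set of signals of $V_{<D+1}$ owned by $p$. Then $\pi$ is a probability
distribution on each $V^p$.

\begin{algorithm}[t!]
\caption{Settle($\ell,\F$)}\label{alg:settle}
\begin{algorithmic}[1]
\Input A menu system $\F$ of depth $\ell\le D+1$
\Output A nonzero plan in which all signals of level at least $\ell$ are settled
\State \textbf{if} $\ell=D+1$ \textbf{then return} Blend($\F$)
\State $\Lambda\gets2^{L_{\ell+1}}$, \ $H\gets2M(nD\Lambda)^n$, \ $\mu\gets0$, \ $t\gets0$
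\State For each $v\in V_\ell$, set $c_v\gets1$ and start a learner for the owner of $v$
\While{$\mu(v)<H$ for all $v\in V_\ell$}
  \State $t\gets t+1$
  \State For each $v\in V_\ell$, draw a menu $\sigma_{t,v}$ from the distribution $h_{t,v}$ of its learner
  \State $\mu_t\gets{}$Settle($\ell+1,\F'$), where $\F'$ extends $\F$ by these menus
  \State \textbf{if} $\mu_t(v)=0$ for all $v\in V_\ell$ \textbf{then return} $\mu_t$\label{ln:early}
  \State Scale $\mu_t$ by the largest $2^j$, $j\in\mathbb{Z}$, that makes $\mu_t(v)\le c_v$ for all $v\in V_\ell$\label{ln:scale}
  \State $\mu\gets\mu+\mu_t$
  \For{each $v\in V_\ell$ with $\mu_t(v)>0$}
    \State Give its learner the weight $\theta_{t,v}=\mu_t(v)/c_v$ and the vector $r_{t,v}$ of~\eqref{eq:r}
    \If{the weights given to this learner sum to at least $M$}
      \State $c_v\gets2c_v$, and replace the learner by a new one
    \EndIf
  \EndFor
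\EndWhile
\State \textbf{return} $\mu$ pruned with $U=V_\ell$, pieces $\mu_1,\dots,\mu_t$, spread $\Lambda$ and $\tau_0=2M$\label{ln:prune}
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[t!]
\caption{Blend($\F$)}\label{alg:blend}
\begin{algorithmic}[1]
\Input A menu system $\F$ of depth $D+1$; write $V=V_{<D+1}$
\Output A nonzero plan on $V$ in which no signal gains much by switching to its menu
\State $H_0\gets D(nD)^n$, \ $\nu\gets0$, \ $B_v\gets1$ for all $v\in V$
\While{$\nu(v)<H_0$ for all $v\in V$}
  \State For each $p$, set $Z_p\gets\sum_{v\in V^p}\pi(v)B_v$ and $x_p(v)\gets\pi(v)B_v/Z_p$ for $v\in V^p$
  \State $\omega\gets\delta\min_pZ_p$, \ $\nu\gets\nu+\omega\cdot x_1\otimes\dots\otimes x_k$
  \State For each $p$, obtain an evaluation $\hu_p$ at $x_1\otimes\dots\otimes x_k$
  \For{each $p$ and each $v\in V^p$}
    \State $g_v\gets\hu_p(\sigma_v)-\hu_p(a_v)$, \ $y_v\gets(\omega/Z_p)\,\pi(v)\,(7\delta-g_v)$
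    \State Multiply $B_v$ by $1+y_v$ rounded down to a multiple of $\delta^2/(4n)$
  \EndFor
\EndWhile
\State Prune $\nu$ with $U=V$, its point masses as pieces, spread $1$ and $\tau_0=D$
\State For each remaining product term and each player, obtain and store an evaluation\label{ln:store}
\State \textbf{return} the pruned plan
\end{algorithmic}
\end{algorithm}

The algorithm calls Settle on a system of depth $1$, with the parameters
$$
L_\ell=n^{2(D+2-\ell)},\qquad 1\le\ell\le D+1 .
$$
Every plan is stored as a weighted sum of product distributions. Pruning in
Blend deletes the profiles that contain a light signal. This restricts each
factor $x_p$ to the other signals, so each term remains a weighted product or
vanishes. Settle only scales, adds and discards such terms. Write a plan
$\mu_t$ as $\sum_i\omega_i\,x_{i,1}\otimes\dots\otimes x_{i,k}$, and let
$\hu_{i,p}$ be the evaluations stored in line~\ref{ln:store} of Blend. For a
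signal $v$ owned by $p$ with $\mu_t(v)>0$, Settle uses
\begin{equation}\label{eq:r}
r_{t,v}=\frac{1}{\mu_t(v)}\sum_i\omega_i\,x_{i,p}(v)\,\hu_{i,p}\ \in[0,1]^{A_p}.
\end{equation}
This is an estimate of the payoffs of $p$'s actions conditional on $v$.

A {\em round} is one pass through the loop of Blend, and an {\em iteration}
is one pass through the while loop of Settle. We call $B_v$ the {\em budget}
of $v$, and $c_v$ its {\em scale}. An {\em epoch} of $v$ is the lifetime of
one of its learners. A run is {\em accurate} if all its evaluations and menus
are accurate. The bounds on the length of a run will hold whether or not it
is accurate.

\begin{lemma}\label{lm:budget}
In Blend, the budgets stay positive, and each round increases
$\sum_{v\in V}\ln B_v$ by at least $\delta^2$.
\end{lemma}

\begin{proof}
Fix a player $p$, and let $b_1,\dots,b_{D+1}$ be the actions along her walk.
By the definition of $\pi$,
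$$
\sum_{v\in V^p}\pi(v)g_v
=\delta\sum_{i=1}^D\mathbb{E}\big[\hu_p(b_{i+1})-\hu_p(b_i)\big]
=\delta\,\mathbb{E}\big[\hu_p(b_{D+1})-\hu_p(b_1)\big]\le\delta .
$$
Put $\eta_p=\omega/Z_p$, so that $0<\eta_p\le\delta$. Since
$|7\delta-g_v|\le2$, we have $|y_v|\le2\delta\le1/2$. Moreover,
$$
\sum_{v\in V^p}y_v\ge6\delta\eta_p,\qquad
\sum_{v\in V^p}y_v^2\le4\eta_p^2\le4\delta\eta_p .
$$
The inequality $\ln(1+y)\ge y-y^2$ holds for $|y|\le1/2$, and it gives
$\sum_{v\in V^p}\ln(1+y_v)\ge2\delta\eta_p$. This is positive for every
player, and some player has $\eta_p=\delta$. So the sum over all of $V$ is at
least $2\delta^2$.

Rounding multiplies $1+y_v\ge1/2$ by a factor of at least $1-\delta^2/(2n)$.
The result is positive, and its logarithm is smaller by at most $\delta^2/n$.
As $|V|\le n$, the total loss is at most $\delta^2$.
\end{proof}

\begin{lemma}\label{lm:blend}
Blend makes at most $n^4$ rounds. It returns a plan $\nu'$ with
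$1\le|\nu'|\le2^{n^2}$ and spread at most $2^{n^2}$ on $V$. In an accurate
run, $G_{\nu'}(v,\sigma_v)\le12\delta\,\nu'(v)$ for every $v\in V$.
\end{lemma}

\begin{proof}
Let $v\in V^p$. A round adds $\omega x_p(v)$ to $\nu(v)$, and it adds at most
$B_vy_v=\omega x_p(v)(7\delta-g_v)$ to $B_v$. So after any number of rounds,
\begin{equation}\label{eq:budget}
0<B_v\le1+\sum_{\text{rounds}}\omega x_p(v)(7\delta-g_v)\le1+2\nu(v).
\end{equation}
At the start of a round, therefore, all budgets are at most $3H_0$. By
Lemma~\ref{lm:budget}, the number of rounds is at most
$1+nD^2\ln(3H_0)$. This is at most $n^4$, because $H_0\le n^{2n+1}$.

Before the last round, $|\nu|=\sum_{v\in V^1}\nu(v)\le nH_0$. The last round
adds $\omega\le3\delta H_0\le H_0$. Hence
$|\nu|\le(n+1)H_0\le2^{n^2}$ at the end. A point mass has spread $1$, and the
loop ends with $\max_v\nu(v)\ge H_0$. So Lemma~\ref{lm:prune} applies with
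$\Lambda=1$ and $\tau_0=D$. By part (i), $\nu'\ne0$ and every nonzero mass
$\nu'(v)$ is at least $1$. This gives the bounds on $|\nu'|$ and on the
spread.

In an accurate run, $g_v$ is within $2\delta$ of
$u_p(\sigma_v,x_{-p})-u_p(a_v,x_{-p})$ in every round. Together
with~\eqref{eq:budget}, this gives
$$
G_\nu(v,\sigma_v)\le\sum_{\text{rounds}}\omega x_p(v)(g_v+2\delta)
\le9\delta\,\nu(v)+1 .
$$
Since $\delta\tau_0=1$, the last claim follows from
Lemma~\ref{lm:prune}(ii).
\end{proof}

\begin{lemma}\label{lm:length}
For $1\le\ell\le D+1$, a call of Settle at depth $\ell$ returns a plan of
total mass between $1/2$ and $2^{L_\ell}$, with spread at most $2^{L_\ell}$
on $V_{<\ell}$. If $\ell\le D$, the call makes at most $n^4L_{\ell+1}$
iterations.
\end{lemma}

\begin{proof}
We use downward induction on $\ell$. The case $\ell=D+1$ is
Lemma~\ref{lm:blend}. Let $\ell\le D$ and write $L=L_{\ell+1}\ge n^2$, so
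that $\Lambda=2^L$. Then
$$
\log H=\log(2M)+n\log(nD)+nL\le2nL .
$$

A completed epoch of scale $c$ adds at least $Mc$ to $\mu(v)$. The completed
epochs of $v$ have scales $1,2,4,\dots,c_v/2$. So at the end of every
iteration,
\begin{equation}\label{eq:scale}
c_v\le1+\mu(v)/M .
\end{equation}
In particular, $c_v\le H$ at the start of every iteration, so $v$ receives
weight in at most $1+\log H$ epochs. The weights in one epoch sum to less
than $M+1$. By the maximality in line~\ref{ln:scale}, each iteration that
reaches this line has some $\theta_{t,v}>1/2$. The number $T$ of iterations
therefore satisfies
$$
T\le1+2n(M+1)(1+\log H)\le1+n^2(1+2nL)\le n^4L .
$$

If the call returns in line~\ref{ln:early}, the remaining claims follow from
the induction hypothesis. Otherwise, the induction hypothesis shows that each
piece $\mu_t$ has spread at most $\Lambda$ on $V_{<\ell}\cup V_\ell$, a
property that scaling preserves. So Lemma~\ref{lm:prune} applies in
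line~\ref{ln:prune}, and the output $\mu'$ is the sum of a nonempty set of
pieces. For a signal $v$ with $\theta_{t,v}>1/2$, and with $c_v$ its scale at
the start of iteration $t$,
$$
1/2<\mu_t(v)\le|\mu_t|\le\Lambda\mu_t(v)\le\Lambda c_v\le\Lambda H .
$$
Hence $1/2\le|\mu'|\le T\Lambda H$. A signal of $V_{<\ell}$ with positive
mass in $\mu'$ has positive mass in some retained piece, so its mass is at
least $1/(2\Lambda)$. Both the total mass and the spread are thus at most
$2T\Lambda^2H$. Finally,
$$
\log(2T\Lambda^2H)\le1+\log(n^4L)+2L+2nL\le n^2L=L_\ell .\qedhere
$$
\end{proof}

\begin{corollary}\label{cor:count}
Put $Q=n^{2D^2}$. Every run makes at most $Q$ calls of Settle and at most $Q$
rounds of Blend in total. It draws at most $nQ$ menus and obtains at most
$2kQ$ evaluations. Moreover, $Q=(k\log N/\eps)^{O(1/\eps^3)}$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lm:length}, the number of calls at any one depth is at most
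$\prod_{\ell=1}^Dn^4L_{\ell+1}=n^{D^2+5D}$. There are $D+1$ depths, each call
of Blend makes at most $n^4$ rounds, and $D\ge21$. This proves the first two
bounds. At most $n$ menus are drawn for each call. Each round needs $k$
evaluations, and its term needs at most $k$ more after pruning. Lastly,
$Q=(kS^D)^{2D^2}$ and $S=(k\log N/\eps)^{O(1)}$.
\end{proof}

\begin{lemma}\label{lm:correct}
In an accurate run, the plan $\mu'$ returned by a call of Settle at depth
$\ell$ has the following properties.
\begin{enumerate}[(i)]
\item $G_{\mu'}(v,\sigma_v)\le12\delta\,\mu'(v)$ for every $v\in V_{<\ell}$.
\item Every signal of level at least $\ell$ is settled in $\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Again we use downward induction. For $\ell=D+1$, claim (i) is part of
Lemma~\ref{lm:blend}, and (ii) holds because only signals of level at most
$D$ have mass.

Let $\ell\le D$. The output is a sum of scaled plans returned by recursive
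calls, and the menus of $V_{<\ell}$ are the same in all these calls. By
linearity, (i) holds, and all signals of level greater than $\ell$ are
settled. A signal of level $\ell$ can have mass only if it lies in $V_\ell$.
If the call returns in line~\ref{ln:early}, none of these has mass, and we
are done.

Otherwise, fix $v\in V_\ell$ with owner $p$, and fix $b\in A_p$. In the rest
of the proof, $t$ ranges over the iterations with $\mu_t(v)>0$, and $\mu$ is
the plan before pruning. Let
$$
f_t(\cdot)=\frac{1}{\mu_t(v)}\sum_{z:\,z_p=v}\mu_t(z)\,u_p(\cdot,z_{-p})
$$
be the true conditional payoff vector. We have three inequalities:
\begin{align*}
f_t(b)-f_t(h_{t,v})&\le r_{t,v}(b)-r_{t,v}(h_{t,v})+2\delta,\\
f_t(h_{t,v})-f_t(\sigma_{t,v})&\le\delta,\\
f_t(\sigma_{t,v})-f_t(a_v)&\le12\delta .
\end{align*}
The first holds because the evaluations in~\eqref{eq:r} are accurate. The
second holds because the menu is accurate against every pure profile of the
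opponents, and hence against any distribution on such profiles. The third is
claim (i) for the recursive call. Adding them, multiplying by $\mu_t(v)$ and
summing over $t$, we get
\begin{equation}\label{eq:gain}
G_\mu(v,b)\le15\delta\,\mu(v)
+\sum_t\mu_t(v)\big(r_{t,v}(b)-r_{t,v}(h_{t,v})\big).
\end{equation}

In an epoch of scale $c$ we have $\mu_t(v)=c\,\theta_{t,v}$. By
Lemma~\ref{lm:hedge} and the bound $D\ln N\le\delta M$, this epoch
contributes at most $\delta Mc+\delta\sum\mu_t(v)$ to the sum
in~\eqref{eq:gain}, where $\sum\mu_t(v)$ is taken over the epoch. This is
also true of the last, unfinished epoch. The scales of all epochs sum to at
most $2c_v$, which is at most $2+2\mu(v)/M$ by~\eqref{eq:scale}. Therefore
$$
G_\mu(v,b)\le18\delta\,\mu(v)+2\delta M .
$$
Lemma~\ref{lm:prune}(ii), with $\gamma=18\delta$ and $\tau_0=2M$, now gives
$G_{\mu'}(v,b)\le21\delta\,\mu'(v)$. So $v$ is settled.
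\end{proof}

\begin{lemma}\label{lm:prob}
$nQ\cdot N^ke^{-2\delta^2S}\le N^{-100k}$. In particular, if menus are drawn
by independent sampling, then they are all accurate with probability at least
$1-N^{-100k}$.
\end{lemma}

\begin{proof}
Put $X=k\ln N>1$. Then $\ln S\le\ln200+\ln X+6\ln D\le13DX$. Since $k\le S$,
we have $\ln n\le2D\ln S$, so $\ln(nQ)\le3D^2\ln n\le78D^4X$. On the other
hand, $2\delta^2S\ge200D^4X$. This proves the inequality. Each menu is
sampled afresh, so Lemma~\ref{lm:sample} applies to it conditionally on the
past. The second claim follows from Corollary~\ref{cor:count} and a union
bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider an accurate run, and let $\mu$ be the plan returned at depth $1$. It
is nonzero by Lemma~\ref{lm:length}, and all signals are settled in it by
Lemma~\ref{lm:correct}. Normalize $\mu$ and erase the levels. For a player
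$p$ and actions $a,b\in A_p$, summing over the signals $v=(p,\ell,a)$ gives
$$
\sum_vG_\mu(v,b)\le21\delta\sum_v\mu(v)\le\eps\sum_v\mu(v).
$$
This is the condition of Definition~\ref{def:ws}. The distribution is a
mixture of at most $Q$ products, and each factor is supported on at most $n$
actions. It remains to carry out an accurate run in each model.

\medskip\noindent
{\em (a) Communication.} Player $p$ computes her own evaluations by rounding
$u_p(\cdot,x_{-p})$ down to multiples of $\delta$. She also runs the learners
of her own signals. Accurate menus exist by Lemmas~\ref{lm:sample}
and~\ref{lm:prob}. She can recognize them because she knows $u_p$, so she
chooses the lexicographically first one and broadcasts it. This takes
$S\lceil\log N\rceil$ bits. In each round of Blend she broadcasts $g_v$ for
every $v\in V^p$. Each $g_v$ is a multiple of $\delta/S$ in $[-1,1]$, so it
takes $O(\log n)$ bits.

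These messages determine all budgets, plans, scales, thresholds and stopping
times. Hence every player can follow the run and knows its output. The run is
always accurate. By Corollary~\ref{cor:count}, it uses
$O(nQ(S\log N+\log n))$ bits.

\medskip\noindent
{\em (b) Queries.} Draw the menus by sampling. To obtain an evaluation for
$p$ at $x$, draw $S$ profiles $s_{-p}$ from $x_{-p}$, query $(b,s_{-p})$ for
each of them and every $b\in A_p$, and average. By Hoeffding's inequality,
the result is inaccurate with probability at most $2Ne^{-2\delta^2S}$. There
are at most $2kQ$ evaluations, and $4k\le n$. So by Lemma~\ref{lm:prob} the
run is accurate with probability at least $1-2N^{-100k}\ge1-N^{-k}$. It makes
at most $2kQNS$ queries.

\medskip\noindent
{\em (c) Extensive-form games.} Let the actions be the reduced pure
strategies. Every pure strategy is equivalent to a reduced one, so no
deviation is lost. We have $k\le m$ and may take $N=2^m$.

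Say that a strategy {\em allows} a leaf $\lambda$ if it makes all of its
owner's moves on the path to $\lambda$. For a product distribution $x$,
$$
u_p(b,x_{-p})=\sum_{\lambda\text{ allowed by }b}w(\lambda),\qquad
w(\lambda)=u_p(\lambda)\,\rho(\lambda)\prod_{q\ne p}
\Pr_{s_q\sim x_q}[s_q\text{ allows }\lambda],
$$
where $\rho(\lambda)$ is the product of the chance probabilities on the path.
We use these exact vectors as evaluations and store them by their leaf
weights. The vectors~\eqref{eq:r} have the same form. So the distribution of
each learner is proportional to
$\exp\big(\sum_{\lambda\text{ allowed by }b}w(\lambda)\big)$ for known
weights $w(\lambda)\in[0,M+1]$.

Such a distribution can be sampled by a standard dynamic program
(see~\cite{FLLK,PengR}). Let $e$ be a move of $p$ at one of her information
sets, or the empty move. Let $w(e)$ be the total weight of the leaves on
whose path the last move of $p$ is $e$. By perfect recall, each information
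set $I$ of $p$ is preceded by a well-defined last move $e(I)$ of $p$,
possibly empty. Compute, from the bottom up,
$$
Y(e)=\exp(w(e))\prod_{I:\,e(I)=e}\ \sum_{e'\text{ at }I}Y(e') .
$$
Then build a strategy from the top down. At each information set that her
earlier choices do not exclude, choose $e'$ with probability proportional to
$Y(e')$. Computing these probabilities to polynomially many bits changes the
law of the whole run by at most $2^{-m-1}$ in total variation. With
Lemma~\ref{lm:prob}, the run is accurate with probability at least
$1-2^{-m}$.

Finally, we bound the lengths of the rational numbers involved. A budget is a
product of at most $n^4$ multiples of $\delta^2/(4n)$, each in $(0,2)$. Each
$\pi(v)$ is a multiple of $\delta S^{-D}$. So the terms produced by Blend
have $n^{O(1)}$ bits. The bounds on total mass in Lemma~\ref{lm:length} and
its proof show that line~\ref{ln:scale} of Settle uses $|j|=O(L_1)$. A term
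is scaled at most $D$ times. Every remaining quantity is obtained from these
terms and the input by a bounded number of nested sums, products and
quotients, each with at most $(mQ)^{O(1)}$ operands. Thus all numbers have
$(mQ)^{O(1)}$ bits, and the running time is
$(mQ)^{O(1)}=(m/\eps)^{O(1/\eps^3)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Althofer}
I.~Alth\"ofer.
On sparse approximations to randomized strategies and convex combinations.
{\em Linear Algebra and its Applications}, 199, 1994.

\bibitem{ADFGSZ}
I.~Anagnostides, C.~Daskalakis, G.~Farina, N.~Golowich, T.~Sandholm, and
B.~H. Zhang.
On the complexity of correlated equilibria beyond normal-form games.
arXiv:2605.17665, 2026.

\bibitem{AHK}
S.~Arora, E.~Hazan, and S.~Kale.
The multiplicative weights update method: a meta-algorithm and applications.
{\em Theory of Computing}, 8, 2012.

\bibitem{Aumann}
R.~J. Aumann.
Subjectivity and correlation in randomized strategies.
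{\em Journal of Mathematical Economics}, 1, 1974.

\bibitem{Survey}
Y.~Babichenko.
Informational bounds on equilibria (a survey).
{\em ACM SIGecom Exchanges}, 17(2), 2020.

\bibitem{BR}
Y.~Babichenko and A.~Rubinstein.
Communication complexity of approximate Nash equilibria.
In {\em STOC}, 2017. arXiv:1608.06580.

\bibitem{BM}
A.~Blum and Y.~Mansour.
From external to internal regret.
{\em Journal of Machine Learning Research}, 8, 2007.

\bibitem{CMS}
N.~Cesa-Bianchi, Y.~Mansour, and G.~Stoltz.
Improved second-order bounds for prediction with expert advice.
{\em Machine Learning}, 66, 2007.

\bibitem{CDT}
X.~Chen, X.~Deng, and S.-H. Teng.
Settling the complexity of computing two-player Nash equilibria.
{\em Journal of the ACM}, 56(3), 2009.

\bibitem{CHPS}
V.~Cheval, F.~Horn, S.~Paul, and M.~Shirmohammadi.
Computing normal-form correlated equilibria in extensive-form games is in PPAD.
arXiv:2611.34897, 2026.

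\bibitem{DDFG}
Y.~Dagan, C.~Daskalakis, M.~Fishelson, and N.~Golowich.
From external to swap regret 2.0: an efficient reduction for large action spaces.
In {\em STOC}, 2024. arXiv:2310.19786.

\bibitem{FLLK}
G.~Farina, C.-W. Lee, H.~Luo, and C.~Kroer.
Kernelized multiplicative weights for 0/1-polyhedral games.
In {\em ICML}, 2022.

\bibitem{FV}
D.~P. Foster and R.~V. Vohra.
Calibrated learning and correlated equilibrium.
{\em Games and Economic Behavior}, 21, 1997.

\bibitem{GK}
A.~Ganor and Karthik~C.~S.
Communication complexity of correlated equilibrium in two-player games.
arXiv:1704.01104, 2017.

\bibitem{GR}
P.~W. Goldberg and A.~Roth.
Bounds for the query complexity of approximate equilibria.
{\em ACM Transactions on Economics and Computation}, 4(4), 2016.

\bibitem{GoosR}
M.~G\"o\"os and A.~Rubinstein.
Near-optimal communication lower bounds for approximate Nash equilibria.
In {\em FOCS}, 2018.

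\bibitem{HM}
S.~Hart and Y.~Mansour.
How long to equilibrium? The communication complexity of uncoupled
equilibrium procedures.
{\em Games and Economic Behavior}, 69, 2010.

\bibitem{HMC}
S.~Hart and A.~Mas-Colell.
A simple adaptive procedure leading to correlated equilibrium.
{\em Econometrica}, 68, 2000.

\bibitem{HS}
S.~Hart and D.~Schmeidler.
Existence of correlated equilibria.
{\em Mathematics of Operations Research}, 14, 1989.

\bibitem{JLB}
A.~X. Jiang and K.~Leyton-Brown.
Polynomial-time computation of exact correlated equilibrium in compact games.
{\em Games and Economic Behavior}, 91, 2015.

\bibitem{LMM}
R.~J. Lipton, E.~Markakis, and A.~Mehta.
Playing large games using simple strategies.
In {\em EC}, 2003.

\bibitem{ORY}
R.~Ostrovsky, Y.~Rabani, and A.~Yousefi.
Strictly balancing matrices in polynomial time using Osborne's iteration.
In {\em ICALP}, 2018.

\bibitem{PapR}
C.~H. Papadimitriou and T.~Roughgarden.
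Computing correlated equilibria in multi-player games.
{\em Journal of the ACM}, 55(3), 2008.

\bibitem{PengR}
B.~Peng and A.~Rubinstein.
Fast swap regret minimization and applications to approximate correlated
equilibria.
In {\em STOC}, 2024. arXiv:2310.19647.

\end{thebibliography}

\end{document}
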